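\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Norm}{\mathrm{N}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\rd}{\mathrm{rd}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Rem}{\mathcal{R}}

\swapnumbers
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Lemma}[subsection]{Lemma}
\newtheorem{Proposition}[subsection]{Proposition}
\newtheorem{Corollary}[subsection]{Corollary}

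\begin{document}

\title[Periodic torus orbits in large degree]{Periodic torus orbits in large degree and the Poisson law for ideal lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the periodic torus orbits attached to the ideal classes of a totally real field whose degree tends to infinity. Suppose that the primes below an absolute constant split in the field, and that two mild conditions on discriminants hold. We show that, along almost every one of these orbits, the short vectors obey the same Poisson law as those of a Haar-random lattice. In particular, random ideal lattices of such fields satisfy the Gaussian heuristic. This is an analogue, in the degree aspect, of the equidistribution theorems of Linnik, Duke, and Einsiedler--Lindenstrauss--Michel--Venkatesh.

The proof uses the recent zero-free half-plane for Dedekind zeta functions, an extrapolation argument for divisor sums, and a diffusion along the torus.
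\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Historical perspective}
Linnik's book \cite{Linnik} is organized around the expectation that the ideal classes of a number field of large discriminant, viewed as lattices, look like random lattices. For quadratic fields he and Skubenko proved this under an auxiliary splitting condition, which Duke \cite{Duke} later removed. Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV} settled the totally real cubic case. Recent preprints \cite{OAI} treat prime degrees, as well as quartic and sextic fields without intermediate fields.

The argument of \cite{ELMV} has two steps. A bound for the Dedekind zeta function shows that ideal lattices satisfy Siegel's mean value formula \cite{Siegel} asymptotically. The measure classification of \cite{EKL} then turns this first moment into equidistribution.

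One can also let the \emph{degree} grow. This is the regime relevant to sphere packing, and to the use of ideal lattices in cryptography \cite{BDPW}. Gargava and Viazovska \cite{GV} carried out the first step in this regime. The second step has no evident counterpart, since the space of lattices changes with the field. Moreover, the first moment alone does not even determine the length of the shortest vector up to a factor $1+o(1)$, because it might be carried by a few lattices with very many short vectors.

In this paper we supply a replacement for the second step. Like Linnik, we need an auxiliary splitting condition.

\subsection{Geometric perspective}
Let $X_n$ be the space of lattices of covolume $1$ in $\R^n$. List the nonzero vectors of $\Lambda\in X_n$ as $\pm v_1,\pm v_2,\dots$ in order of length, and let $\V_j(\Lambda)$ be the volume of the ball of radius $|v_j|$. By the work of Rogers \cite{Rogers} and S\"odergren \cite{Sod}, if $\Lambda$ is Haar-random and $n\to\infty$, then $\{\V_j(\Lambda)\}_{j\ge1}$ converges to the Poisson process of intensity $\frac12$ on $(0,\infty)$. We take this law as the meaning of equidistribution in growing dimension.

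Let $K$ be a totally real field of degree $n$ and discriminant $D$, embedded in $\R^n$ by its real places. Its \emph{packet} $Y_K\subset X_n$ consists of the lattices $t\fa$ of covolume $1$, where $\fa$ is a fractional ideal and $t$ is a diagonal matrix. The packet is a compact abelian group, and $\mu_K$ denotes its Haar probability measure. Let $H$ be the group of diagonal matrices of determinant $\pm1$. Then $Y_K$ is a union of periodic $H$-orbits of equal volume, one for each ideal class.

\subsection{Statement of results}
Write $\rd(F)=D_F^{1/[F:\Q]}$ for the root discriminant of a field $F$. We consider the following conditions on $K$.
\begin{enumerate}
\item[(L)] Every prime $p\le P_0$ splits completely in $K$.
\item[(S)] Every subfield $F\subseteq K$ with $[K:F]\le\log n$ has $\rd(F)\ge n^2$.
\item[(D)] $\log\log D\le n^{1/3}$.
\end{enumerate}
If $K$ has no intermediate fields, then (S) and (D) just say that $n^{2n}\le D\le \exp\exp(n^{1/3})$.

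\begin{Theorem}\label{main}
There is an absolute constant $P_0$ with the following property. Let $K$ run through a sequence of totally real fields of degree $n\to\infty$ satisfying \textup{(L)}, \textup{(S)} and \textup{(D)}. Then:
\begin{enumerate}
\item Under $\mu_K$, the process $\{\V_j(\Lambda)\}_{j\ge1}$ converges in law to the Poisson process of intensity $\frac12$ on $(0,\infty)$.
\item The same holds for almost every single orbit. That is, after a proportion $o(1)$ of the ideal classes of each field is discarded, it holds along any sequence of the remaining periodic orbits.
\end{enumerate}
\end{Theorem}

Let $\omega_n$ be the volume of the unit ball. Taking $j=1$ gives the Gaussian heuristic, with its exact fluctuations.

\begin{Corollary}
For these fields, $\mu_K\{\V_1>V\}\to e^{-V/2}$ for every $V>0$. In particular, the shortest vector of a random ideal lattice has length $(1+O(1/n))\,\omega_n^{-1/n}$ in probability.
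\end{Corollary}

Such fields exist in every large degree. Take a monic integral polynomial which is close, over $\R$ and over $\Q_p$ for $p\le P_0$, to a product of distinct linear factors. Require it to be Eisenstein at a prime between $n^3$ and $2n^3$, and to have irreducible factors of degrees $n-1$ and $1$ modulo another such prime. The Chinese remainder theorem achieves this with $\log D\le n^{O(1)}$. The Galois group is then doubly transitive, so there are no intermediate fields, and $D\ge n^{3(n-1)}$.

\subsection{About the proof}
We do not assume the Riemann hypothesis. The one deep input is a zero-free half-plane for Dedekind zeta functions that is the same for all fields (Theorem \ref{QRH}). It is due to Cureton and Thorner \cite{CT} and was sharpened by Liu \cite{Liu}; both papers are at present preprints. We use it only to count ideals and prime ideals.

The main work is to count \emph{pairs} of short vectors. Once that is done, invariance under $H$ yields the whole Poisson law, and no higher moments are needed.

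\subsection{Scope of the method}
\subsubsection{The splitting condition}
We have not been able to remove (L), so the theorem is closer to Linnik's than to Duke's. It does not cover cyclotomic fields. For the method of \S\ref{sec:pairs} to work, a typical ideal must have at least a large constant times $n$ small prime factors, and (L) guarantees this.

\subsubsection{The other conditions}
Condition (S) is automatic if all primes up to $(\log n)^C$ split in $K$, for a suitable absolute $C$; this follows from Lemma \ref{ideals}(3). Condition (D) allows a crude treatment of large prime factors.

\subsubsection{Fixed degree}
The argument needs $n\to\infty$. In particular it gives no power-saving rate in the cubic theorem of \cite{ELMV}, and we do not know how to obtain one.

\subsection{Connection to existing work}
The closest earlier result is the mean value theorem of \cite{GV}. It is proved there for cyclotomic fields and, conditionally, for other fields of growing root discriminant. Proposition \ref{siegel} below is a variant of it. Higher moments and shortest vectors of \emph{module} lattices of sufficiently large rank are treated in \cite{GSV,GSVV} by a Rogers integration formula. No such formula is available for ideal lattices, which have rank one.

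Several of our tools have a history. Bounding oscillating divisor sums by their absolute values goes back to Hooley \cite{Hooley}; compare also Holowinsky \cite{Hol}. The extrapolation in \S\ref{sec:pairs} is similar in spirit to the use of slow variation in Soundararajan's weak subconvexity \cite{Sound}. The idea of identifying an extremal process through its invariance under independent Gaussian displacements is due to Biskup and Louidor \cite{BL}, building on Liggett \cite{Liggett}; see also Subag and Zeitouni \cite{SZ}.

\subsection{Organization of the paper}
In \S\ref{sec:overview} we outline the argument, and in \S\ref{sec:notation} we fix notation.

In \S\ref{sec:one} we count single vectors. In \S\ref{sec:small} we show that $K$ has few elements of small height.

In \S\ref{sec:pairs} we prove the main estimate for pairs, and in \S\ref{sec:arch} we construct the test functions to which it is applied.

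In \S\ref{sec:proof} we deduce Theorem \ref{main}. Appendix \ref{sec:app} derives what we need from the zero-free half-plane.

\section{An overview of the proof}\label{sec:overview}

\subsection{From pairs of vectors to divisors}
A nonzero vector $v\in\Lambda$ determines an integral ideal $\fm$ with $\Lambda=v\fm^{-1}$. A second vector is then $w=\alpha v$ with $\alpha\in\fm^{-1}$. Apply Poisson summation in $\alpha$. The zero frequency gives the answer expected for a random lattice. The remainder $\Rem$ is a sum over the nonzero $\xi$ in the inverse different $\fd^{-1}$, and over the divisors $\fm$ of $\xi\fd$ of a prescribed size.

Estimating this sum by absolute values gives only $|\Rem|\le C^n$. We need $\Rem=o(1)$.

\subsection{Extrapolation}
Let $\Rem(h)$ be the same sum with the prescribed size of $\fm$ reduced by a factor $e^{h}$. We establish two facts.
\begin{enumerate}
\item[(A)] If $h\ge h_0n$, then $\Rem(h)$ is exponentially small. The lattices $\fm^{-1}$ are then so sparse that $\Rem(h)$ is hardly larger than a single term of the sum over $\alpha$. A single term is exponentially small, because a random diagonal translate which keeps $v$ short rarely keeps $\alpha v$ short.
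\item[(B)] Up to an exponentially small error, $h\mapsto\Rem(h)$ contains only very low frequencies. This is because $\xi\fd$ has many small prime factors, each of which may or may not be put into $\fm$. Here we use (L).
\end{enumerate}
A function satisfying (B) can be extrapolated from $h\ge h_0n$ back to $h=0$ at a cost $e^{\eps n}$. So $\Rem=\Rem(0)$ is exponentially small.

The reasoning in (A) fails when most conjugates of $\alpha$ are near $\pm1$. But then $v+w$ or $v-w$ has many tiny coordinates, and the first moment rules this out.

\subsection{Diffusion along the torus}
Move $\Lambda$ by a random element of $H$ with entries $1+O(n^{-1/2})$. The numbers $\log\V_j$ then undergo asymptotically independent Gaussian displacements, while their joint law does not change. After a large displacement, each point is unlikely to land in a given interval. The pair count shows that the sum of these small probabilities is nearly constant, and this forces the Poisson law.

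\section{Notation}\label{sec:notation}

\subsection{Conventions}
Throughout, $K$ satisfies (L), (S) and (D) with $P_0\ge2$, and $n$ is large. In particular $D\ge n^{2n}$. The notation $o(1)$ refers to $n\to\infty$. The letter $C$ denotes a constant independent of $K$ and $P_0$, and $B$ denotes a quantity of size $(\log D)^{O(1)}\le\exp(O(n^{1/3}))$. Both may change from line to line. We write $g$ for a standard Gaussian variable.

Let $\rho$ be the residue of $\zeta_K$ at $1$, and let $\fd$ be the different. Vectors in $\R^n$ are multiplied coordinatewise. For $x\in\R^n$ and a function $f$ on $\R$, put
\[
\Norm x=|x_1\cdots x_n|,\qquad \langle f(x)\rangle=\frac1n\sum_i f(x_i).
\]
Ideals are nonzero and integral unless they are written as inverses. We put $u_\fm=\log(\Norm\fm/\sqrt D)$. The lattice $\fm^{-1}$ has covolume $e^{-u_\fm}$, and its dual is $\fm\fd^{-1}$.

\subsection{Unfolding}
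For $0\neq v\in\Lambda\in Y_K$, let $\fm(v)$ be the ideal with $\Lambda=v\,\fm(v)^{-1}$. The map $(\Lambda,v)\mapsto(\fm(v),v)$ is a bijection onto the pairs $(\fm,v)$ with $\log\Norm v=u_\fm$.

Write $dx/\Norm x=d\sigma_u\,du$, where $\sigma_u$ is an $H$-invariant measure on the hypersurface $\log\Norm x=u$. For a function $f$ on $\R^n$, put $f^\flat(u)=e^u\int f\,d\sigma_u$. This is the density of the push-forward of $f(x)\,dx$ under $\log\Norm$. By the class number formula, $Y_K$ has volume $\rho\sqrt D$ with respect to $\sigma_0$. This gives Hecke's unfolding: for each $\fm$,
\begin{equation}\label{unfold}
\E\sum_{v\in\Lambda\setminus0,\ \fm(v)=\fm}f(v)=\frac{f^\flat(u_\fm)}{\rho\,\Norm\fm},
\end{equation}
where the expectation is with respect to $\mu_K$.

\subsection{Regular ideals}
Put
\[
z=e^{\sqrt n},\qquad \ell=\frac1n\sum_{\Norm\fp\le z}\frac{\log\Norm\fp}{\Norm\fp-1}.
\]
Since $2$ splits, $\ell\ge\log2$. Let $S$ be the set of primes of $K$ above the primes $p\le P_0$. Factor an ideal as $\fm=\fs\fe\fr$, where $\fs$ is the product of the primes of $S$ that divide $\fm$ exactly once, and $\fr$ is the part of $\fm$ supported on primes of norm greater than $z$. We call $\fm$ \emph{regular} if $\Norm\fe\le e^{3\ell n}$ and $\fr$ has at most $\sqrt n$ prime factors, counted with multiplicity. There is no condition on $\fs$.

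\section{Single vectors}\label{sec:one}

Let $I(x)$ be the number of ideals of norm at most $x$. The following lemma is proved in Appendix \ref{sec:app}.

\begin{Lemma}\label{ideals}
With absolute implied constants:
\begin{enumerate}
\item $\prod_{\Norm\fp\le z}(1-1/\Norm\fp)^{-1}\asymp\rho\sqrt n$.
\item $I(x)\le B\rho x$ for all $x>0$, and $I(x)=(1+o(1))\rho x$ uniformly for $x\ge D^{1/4}$.
\item $\ell\ll 1+\log\log(3\,\rd(F))+\sqrt n/[F:\Q]$ for every subfield $F\neq\Q$ of $K$. This part does not use \textup{(S)}.
\item Uniformly for $x\le D$, there are $o(\rho x)$ irregular ideals of norm at most $x$.
\end{enumerate}
\end{Lemma}

Put $\partial=\frac1n\sum_ix_i\frac{\partial}{\partial x_i}$.

\begin{Proposition}[Siegel's formula]\label{siegel}
\begin{enumerate}
\item Let $E$ be a Borel subset of the ball $|x|\le\sqrt n$, star-shaped about $0$. The expected number of nonzero $v\in\Lambda\cap E$ is $(1+o(1))\vol(E)+o(1)$. Those with $\fm(v)$ irregular contribute $o(\vol(E))$.
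\item If $f$ is smooth and $|f|+|\partial f|\le C^ne^{-|x|^2}$, then
\[
\E\sum_{v\in\Lambda\setminus0}f(v)=\int f+o\Big(1+\int|\partial f|\Big).
\]
\end{enumerate}
\end{Proposition}

\begin{proof}
In (1) take $f=1_E$. Put $j(u)=\int f\,d\sigma_u$ and $\nu(u)=I(e^u\sqrt D)/(\rho e^u\sqrt D)$. By \eqref{unfold} and partial summation,
\[
\E\sum_{v\ne0}f(v)=-\int\nu(u)\,e^u\,dj(u).
\]
With $1$ in place of $\nu$, the right side is $\int f$. In case (2) we have $e^u\,dj=(\partial f)^\flat\,du$. In case (1), $-e^u\,dj$ is a positive measure, and its mass below $u$ is at most $\vol\{x\in E:\log\Norm x\le u\}$. In both cases, the range $u<-\frac14\log D$ therefore contributes at most
\[
BD^{-1/8}\int C^ne^{-|x|^2}(\Norm x)^{-1/2}\,dx=o(1).
\]
In the remaining range $\nu=1+o(1)$. For the irregular vectors, note that $\Norm x\le1$ on $E$, and use Lemma \ref{ideals}(4) in the same formula.
\end{proof}

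\subsection{Short vectors}\label{typical}
For $v\in\R^n$ put
\[
\bar v=\sqrt{2\pi e}\;v,\qquad \gamma(v)=e^{(n-|\bar v|^2)/2},\qquad L(v)=\tfrac12\big(|\bar v|^2-n-\log\pi n\big).
\]
Then $\gamma$ is a probability density, under which the $\bar v_i$ are independent standard Gaussians, and $e^{-L}=\sqrt{\pi n}\,\gamma$. By Stirling's formula, $\vol\{L\le a\}\to e^a$ for each $a$. Thus $L(v_j)$ plays the role of $\log\V_j$.

We shall use the functions
\[
\chi(y)=\cos(\sqrt2\,y)-2e^{-1/2}\cos y+e^{-1},\qquad q(\alpha)=\E\chi(\alpha g)=\big(e^{-\alpha^2/2}-e^{-1/2}\big)^2 .
\]
Note that $|\chi|\le3$. The function $q$ vanishes at $\pm1$ and is bounded away from $0$ outside any neighbourhood of these points.

Fix $a\in\R$, and call a nonzero $v\in\Lambda$ \emph{short} if $L(v)\le a$. Call a short vector \emph{typical} if $\fm(v)$ is regular, $L(v)\ge-\log n$, and
\[
|\langle f(\bar v)\rangle-\E f(g)|\le\eps_n\quad\text{for } f(y)=y^2,\ y^4,\ |y|^{-2/3},\ \chi(y).
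\]
If $\eps_n\to0$ slowly enough, the expected number of atypical short vectors is $o(1)$. Indeed, by the law of large numbers on the sphere, the short vectors with $L\ge-\log n$ that fail the last condition lie in a cone which occupies a proportion $o(1)$ of the ball $\{L\le a\}$. So Proposition \ref{siegel}(1) disposes of each of the three conditions.

\section{Elements of small height}\label{sec:small}

For $R>0$ put
\[
G_R(\alpha)=\prod_i\frac1{1+\alpha_i^2/R^2},\qquad\text{so that}\qquad \widehat G_R(\xi)=\prod_i\pi Re^{-2\pi R|\xi_i|}.
\]

\begin{Lemma}\label{small}
Fix $R,A,\eps>0$. For large $n$, every ideal $\fb$ with $\Norm\fb\le e^{(3\ell+A)n}$ satisfies $\sum_{\alpha\in\fb^{-1}}G_R(\alpha)\le e^{\eps n}$.
\end{Lemma}

We use the linear Kneser theorem of Hou, Leung and Xiang \cite{HLX}. Let $U,U'$ be nonzero $\Q$-subspaces of $K$, let $UU'$ be the span of their products, and let $E=\{x\in K:xUU'\subseteq UU'\}$, which is a subfield. The theorem states that
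\[
\dim UU'\ge\dim U+\dim U'-\dim E .
\]

\begin{proof}
Implied constants here may depend on $R,A,\eps$. Tile $\R^n$ by cubes of side $R'$ centred at the points of $R'\Z^n$. For a large constant $R'\ge1$, the suprema of $G_R$ on these cubes sum to at most $e^{\eps n/2}$. Each cube contains at most $\#\mathcal A$ points of $\fb^{-1}$, where
\[
\mathcal A=\{\alpha\in\fb^{-1}:|\alpha|_\infty\le R'\}.
\]
So it suffices to derive a contradiction from $\#\mathcal A>e^{\eps n/2}$.

Let $W$ be the $\Q$-span of $\mathcal A$, and put $d=\dim W$. Note that $1\in W$. Distinct points of $\fb^{-1}$ are at sup-distance at least $(\Norm\fb)^{-1/n}=e^{-O(\ell)}$. Comparing volumes in $W\otimes\R$ gives $\#\mathcal A\le e^{O(\ell d)}$, and so $d\gg n/\ell$.

Let $F$ be the field generated by $W$, and let $m\ge d$ be its degree. Suppose that $W^j\ne F$, and let $E$ be the stabilizer of $W^j$. Since $E\subseteq W^j$, the field $E$ does not contain $W$. Hence $\dim EW\ge2\dim E$. Kneser's theorem, applied to $EW^{j-1}$ and $EW$, gives $\dim W^j\ge\dim W^{j-1}+d/2$. It follows that $W^j=F$ for some $j\ll n/d\ll\ell$.

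Thus $F$ has a $\Q$-basis consisting of elements of $\fc^{-1}:=F\cap\fb^{-j}$ of sup-norm at most $R'^j$. The ideal $\fc$ of $F$ has norm at most $(\Norm\fb)^{jm/n}$. Hadamard's inequality gives $\sqrt{D_F}/\Norm\fc\le(\sqrt m\,R'^j)^m$, and therefore
\[
\log\rd(F)\le\log n+O(\ell^2).
\]
On the other hand $\sqrt n/m\ll\ell/\sqrt n$, so Lemma \ref{ideals}(3) gives $\ell\ll1+\log\log(3\,\rd(F))$. The two inequalities force $\rd(F)\le n^{1+o(1)}$ and $[K:F]\ll\ell\ll\log\log n$. This contradicts (S).
\end{proof}

\section{Pairs of vectors: the main estimate}\label{sec:pairs}

\subsection{Divisor sums}
Put
\[
\tau(\fn,t)=\sum_{\fm\mid\fn,\ \fm\text{ regular}}(\Norm\fm)^{it},\qquad \Delta(t)=\sum_{p\le P_0}\frac{1-\cos(t\log p)}p .
\]

\begin{Lemma}\label{divisor}
Fix $P_0$, $R\ge1$ and $\eps>0$. For large $n$, all $t\in\R$ and all $y\in\R^n$,
\[
\frac1{\rho\sqrt D}\sum_{\xi\in\fd^{-1}\setminus0}|\tau(\xi\fd,t)|\,\widehat G_R(\xi-y)\le e^{\eps n-n\Delta(t)/4}\prod_i(1+|y_i|).
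\]
\end{Lemma}

\begin{proof}
Let $\fn=\xi\fd$, and write its regular divisors as $\fs\fe\fr$. For fixed $\fe$ and $\fr$, the sum over $\fs$ equals $\prod(1+\Norm\fp^{it})$, taken over the $\fp\in S$ that divide $\fn$ but not $\fe$. Put $\lambda(\fp)=\max(0,|1+\Norm\fp^{it}|-1)$, and extend $\lambda$ multiplicatively. Then
\[
|\tau(\fn,t)|\le M(\xi)\sum_{\fs\fe\mid\fn}\lambda(\fs),
\]
where $M(\xi)$ is the number of choices of $\fr$, and $\fs\fe$ runs over regular ideals with no prime factor of norm greater than $z$.

The ideal $\fn$ has at most $\log\Norm\fn\le\log D+\sum\log(1+|\xi_i|)$ prime factors of norm greater than $z$. Since $\log D\ge n$, condition (D) gives
\[
M(\xi)\le(1+\log D)^{\sqrt n}\prod_i(1+|\xi_i|)^{1/\sqrt n}\le e^{o(n)}\prod_i(1+|y_i|)\,e^{|\xi_i-y_i|/\sqrt n}.
\]
The last exponential is absorbed, at a cost $e^{o(n)}$, by replacing $R$ with $R_1=R-1/(2\pi\sqrt n)$.

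Now fix $\fb=\fs\fe$. Its norm is at most $e^{(3\ell+A)n}$, with $A=\sum_{p\le P_0}\log p$. Poisson summation and Lemma \ref{small} give
\[
\sum_{\xi\in\fb\fd^{-1}}\widehat G_{R_1}(\xi-y)\le\frac{\sqrt D}{\Norm\fb}\sum_{\alpha\in\fb^{-1}}G_R(\alpha)\le\frac{\sqrt D}{\Norm\fb}\,e^{\eps n/2}.
\]

It remains to sum $\lambda(\fs)/\Norm(\fs\fe)$. Dropping the bound on $\Norm\fe$, we obtain an Euler product over $\Norm\fp\le z$. Its factor at $\fp\notin S$ is $(1-1/\Norm\fp)^{-1}$. At a prime $\fp\in S$ above $p$ we have $1-\lambda(\fp)\ge\frac12(1-\cos(t\log p))$, so the factor is
\[
\Big(1-\frac1p\Big)^{-1}-\frac{1-\lambda(\fp)}p\le\Big(1-\frac1p\Big)^{-1}\exp\Big(-\frac{1-\cos(t\log p)}{4p}\Big).
\]
There are $n$ primes above each $p\le P_0$. By Lemma \ref{ideals}(1), the product is $\ll\rho\sqrt n\,e^{-n\Delta(t)/4}$.
\end{proof}

\subsection{The remainder}
Let $k(\alpha,u)$ be a continuous integrable function on $\R^n\times\R$. Its Fourier transform is
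\[
\widetilde k(\xi,t)=\iint k(\alpha,u)\,e^{-2\pi i\xi\cdot\alpha-itu}\,d\alpha\,du .
\]
For $h\in\R$ put
\[
\Rem(h)=\sum_{\fm\text{ regular}}\frac1{\rho\,\Norm\fm}\Big(\sum_{\alpha\in\fm^{-1}}k(\alpha,u_\fm+h)-e^{u_\fm}\int k(\alpha,u_\fm+h)\,d\alpha\Big).
\]

\begin{Proposition}\label{core}
Given $R,C_0\ge1$ and $c>0$, there is a choice of $P_0$ for which the following holds. Suppose that
\begin{align}
|k(\alpha,u)|&\le\min\big(e^{-cn},\,C_0^ne^{-2u}\big)\,G_R(\alpha),\label{K1}\\
|\widetilde k(\xi,t)|&\le C_0^n\,(1+|t|)^{-n}\prod_i(1+|\xi_i|)^{-3}.\label{K2}
\end{align}
Then $\Rem(0)\ll e^{-cn/4}$ for large $n$.
\end{Proposition}

\begin{proof}
\emph{Step 1: large shifts.} Let $w(u)$ denote the minimum in \eqref{K1}. Bound $k$ by $wG_R$, and apply Poisson summation to $G_R$. This gives
\[
|\Rem(h)|\le\frac1{\rho\sqrt D}\sum_{\fm\text{ regular}}w(u_\fm+h)\Big(2\widehat G_R(0)+\sum_{\xi\in\fm\fd^{-1}\setminus0}\widehat G_R(\xi)\Big).
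\]
Since $w$ is nonincreasing and $I(x)\le B\rho x$, the terms $2\widehat G_R(0)$ contribute at most
\[
2(\pi R)^nB\int e^uw(u+h)\,du\le4B(\pi RC_0)^ne^{-h}.
\]
The other terms contribute at most $e^{-3cn/4}$, by Lemma \ref{divisor} with $t=0$ and $\eps=c/4$. So there is $h_0=h_0(R,C_0,c)>0$ with
\begin{equation}\label{deep}
|\Rem(h)|\le e^{-cn/2}\qquad(h\ge h_0n).
\end{equation}

\emph{Step 2: frequencies.} Now apply Poisson summation to $k$ itself, which \eqref{K1} and \eqref{K2} permit, followed by Fourier inversion in $u$. We obtain
\[
\Rem(h)=\int r(t)e^{ith}\,dt,\qquad r(t)=\frac{D^{-it/2}}{2\pi\rho\sqrt D}\sum_{\xi\in\fd^{-1}\setminus0}\tau(\xi\fd,t)\,\widetilde k(\xi,t).
\]
The function $\prod(1+|\xi_i|)^{-3}$ is at most $C^n$ times its convolution with $\widehat G_1$. Hence Lemma \ref{divisor}, integrated over $y$, shows that everything converges absolutely and that
\begin{equation}\label{rbound}
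|r(t)|\le C_1^n(1+|t|)^{-n}e^{-n\Delta(t)/4}.
\end{equation}
Here $C_1\ge1$ depends only on $C_0$, and in particular not on $P_0$.

\emph{Step 3: extrapolation.} Put $\theta=c/(4\log9)$, $m=\lceil\theta n\rceil$ and $s=h_0/\theta$. Consider the polynomial
\[
\mathcal P(x)=\sum_{l=m}^{2m}\binom{2m}lx^l(1-x)^{2m-l}=\sum_{l=m}^{2m}a_lx^l .
\]
We have $\sum|a_l|\le9^m\ll e^{cn/4}$. Also $|1-\mathcal P(x)|\le(4|1-x|)^m$ when $|x|=1$ and $|1-x|\le1$, since $1-\mathcal P$ is the sum of the binomial terms with $l<m$. By Step 2,
\[
\Rem(0)=\sum_{l=m}^{2m}a_l\,\Rem(ls)+\int r(t)\big(1-\mathcal P(e^{ist})\big)\,dt .
\]
Since $ms\ge h_0n$, the sum is $\ll e^{-cn/4}$ by \eqref{deep}.

For the integral, choose $\eta>0$ with $(4s\eta)^\theta\le e^{-c}/C_1$, and put $T=C_1e^{c+1}$. By \eqref{rbound}, the ranges $|t|\le\eta$ and $|t|\ge T$ contribute $\ll e^{-cn/4}$.

For each $t\ne0$, the ratio $\zeta(\sigma)/|\zeta(\sigma+it)|$ tends to infinity as $\sigma\downarrow1$. Therefore $\Delta(t)$ increases to infinity with $P_0$. By compactness we can choose $P_0$ so that $\Delta(t)\ge4(c+\log C_1)$ for all $\eta\le|t|\le T$. This range then contributes $\ll e^{-cn/4}$ as well.
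\end{proof}

\section{The archimedean test function}\label{sec:arch}

We first isolate the pairs for which no bound like \eqref{K1} can hold.

\begin{Lemma}\label{parallel}
There are an absolute constant $c_0\in(0,1)$ and star-shaped sets $E_n\subset\{|x|\le\sqrt n\}$ with $\vol(E_n)\to0$, such that the following holds. If $v,w$ are short and $\langle q(w/v)\rangle\le c_0$, then $v+w$ or $v-w$ lies in $E_n$.
\end{Lemma}

\begin{proof}
Let $E_n$ consist of the $x$ with $|x|\le\sqrt n$ that have at least $n/4$ coordinates in $[-\theta,\theta]$. Comparison with $e^{\pi n-\pi|x|^2}$ gives $\vol(E_n)\le(2e^\pi)^n(2\theta)^{n/4}$. This tends to $0$ for a small absolute $\theta$.

If $c_0$ is small enough, then $w_i/v_i$ is within $\theta$ of $\pm1$ for all but $n/4$ indices. Also $|v_i|\le1$ for all but $n/4$ indices, because $|v|^2\le n/4$. One of the two signs occurs for at least $n/4$ of the remaining indices.
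\end{proof}

Call $(v,w)$ \emph{separated} if $\langle q(w/v)\rangle>c_0$. Define also
\[
Q(v,w)=\frac1n\sum_i(\bar v_i^2-1)(\bar w_i^2-1).
\]

\subsection{The cutoff}\label{cutoff}
Put $\beta=c_0/40$ and $c_1=\beta c_0/2=20\beta^2$. For $x,\alpha\in\R$ let
\[
b(x,\alpha)=\tfrac12(1-\alpha^2x^2)+\beta\big(\chi(\alpha x)-q(\alpha)\big)+2\log(1+\alpha^2/R^2).
\]
For vectors $v$ and $w=\alpha v$, put $Z=c_1n+\sum_ib(\bar v_i,\alpha_i)$ and
\begin{equation}\label{Psi}
\Psi(v,w)=\Prob\big(Z+g\sqrt{c_1n/2}\le0\big)=\frac1{2\pi i}\int_{\Re s=1/2}e^{-sZ+s^2c_1n/4}\,\frac{ds}s .
\end{equation}
Then $0\le\Psi\le1$, and Markov's inequality gives $\Psi\le e^{-Z+c_1n/4}$.

Suppose that $v$ and $w$ are typical. By H\"older's inequality,
\[
\langle\log(1+\alpha^2/R^2)\rangle\ll R^{-1/2}\langle|\alpha|^{1/2}\rangle\le R^{-1/2}\langle\bar w^2\rangle^{1/4}\langle|\bar v|^{-2/3}\rangle^{3/4}\ll R^{-1/2}.
\]
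We fix an absolute $R\ge1$ for which the left side is at most $c_1/8$. If the pair is also separated, then $Z/n\le c_1-\beta c_0+c_1/4+o(1)\le-c_1/2$. Thus
\begin{equation}\label{Psione}
\Psi(v,w)=1-o(1)\quad\text{for separated pairs of typical vectors.}
\end{equation}

\subsection{The radial weight}
Call an integrable function $\kappa>0$ on $\R$ \emph{admissible} if $|\kappa'|\le\kappa$ and $\int\kappa(x)e^{-itx}dx$ vanishes for $|t|\ge1$. The convolution $\kappa_0$ of the Fej\'er kernel with $\frac12e^{-|x|}$ is an admissible probability density. Its convolution with any nonzero, nonnegative integrable function is again admissible.

Fix an admissible $\kappa$, on which implied constants may now depend. For integers $|j|\le2$, put
\[
\varphi(v)=e^{-L(v)}\kappa(L(v)),\qquad F_j(v,w)=\varphi(v)\varphi(w)\Psi(v,w)e^{ijQ(v,w)}.
\]
Then $\varphi\ll\sqrt n\,\gamma$. Under $\gamma$, the variable $|\bar v|^2/2$ has the Gamma distribution of shape $n/2$, whose density is at most $(1+o(1))/\sqrt{\pi n}$. Therefore
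\begin{equation}\label{phimass}
\int\varphi\le\int\kappa+o(1).
\end{equation}

\begin{Proposition}\label{pairs}
There is an absolute choice of $P_0$ such that, for every admissible $\kappa$,
\[
\E\sum_{\fm(v)\text{ regular}}\ \sum_{w\in\Lambda}F_j(v,w)=\E\sum_{\fm(v)\text{ regular}}\int F_j(v,w)\,dw+o(1).
\]
\end{Proposition}

\begin{proof}
Let $k(\alpha,\cdot)=f^\flat$, where $f(v)=F_j(v,\alpha v)$. By \eqref{unfold} and the identity $dw=\Norm v\,d\alpha$, the difference of the two expectations is $\Rem(0)$. By Proposition \ref{core}, it suffices to verify \eqref{K1} and \eqref{K2} for large $n$, with absolute constants $c$ and $C_0$.

\emph{Proof of \eqref{K1}.} We use $\Psi\le e^{-Z+c_1n/4}$. The first term of $b$ cancels $\gamma(w)$, and so
\[
|F_j(v,\alpha v)|\ll n\,e^{-3c_1n/4}\,G_R(\alpha)\cdot\gamma(v)\prod_ie^{-\beta(\chi(\alpha_i\bar v_i)-q(\alpha_i))}.
\]
The expression after the dot is the density of a product measure in $v$. By Hoeffding's lemma, each factor has mass at most $e^{9\beta^2/2}\le e^{c_1/4}$. After normalization, $\log|v_1|$ has a density bounded by an absolute constant. The same is then true of $\log\Norm v$, a sum of independent variables. Hence $|k(\alpha,u)|\ll ne^{-c_1n/2}G_R(\alpha)$. The same argument with an extra factor $(\Norm v)^2$ gives $e^{2u}|k(\alpha,u)|\le C^nG_R(\alpha)$. So \eqref{K1} holds with $c=c_1/3$.

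\emph{Proof of \eqref{K2}.} Expand both factors $\kappa$ as Fourier integrals, and use the integral in \eqref{Psi}. This gives
\[
F_j(v,\alpha v)=\int_{[-1,1]^2\times\R}A(s)\prod_if_s(\bar v_i,\alpha_i)\,ds,\qquad |A(s)|\ll C^ne^{-c_1ns_3^2/4}.
\]
Here $s=(s_1,s_2,s_3)$, and with $y=\alpha x$,
\[
\log f_s(x,\alpha)=-(1-is_1)\frac{x^2}2-(1-is_2)\frac{y^2}2-\Big(\frac12+is_3\Big)b(x,\alpha)+\frac{ij}n(x^2-1)(y^2-1).
\]
We have $|f_s|\ll e^{-x^2/2-y^2/4}(1+\alpha^2)^{-1}$. Each application of $\partial_\alpha$ or $x\partial_x$ costs a factor $1+|s_3|$ and a polynomial in $|x|$ and $|y|$. Integrating by parts up to three times in $\alpha$, and once in $x$, we find
\[
\iint f_s(x,\alpha)\,e^{-2\pi i\xi\alpha}|x|^{-it}\,dx\,d\alpha\ll\frac{(1+|s_3|)^4}{(1+|\xi|)^3(1+|t|)},
\]
with an absolute constant. Up to a factor of modulus $(2\pi e)^{-n/2}$, the transform $\widetilde k$ is the integral against $A(s)$ of a product of $n$ such expressions. Since $\int(1+|s_3|)^{4n}e^{-c_1ns_3^2/4}ds_3\le C^n$, the bound \eqref{K2} follows.
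\end{proof}

From now on $P_0$ has this value. We collect the consequences that will be used.

\begin{Corollary}\label{harvest}
Fix $a$, and define short and typical vectors as in \S\ref{typical}.
\begin{enumerate}
\item For admissible $\kappa$, the sum of $\varphi(v)\varphi(w)$ over separated pairs of typical vectors has expectation at most $(\int\kappa)^2+o(1)$.
\item With probability $1-o(1)$, all short vectors are typical, and any two with $w\ne\pm v$ are separated and satisfy $Q(v,w)=o(1)$.
\item The number of short vectors is uniformly integrable as $n\to\infty$.
\end{enumerate}
\end{Corollary}

\begin{proof}
We have $\int F_0(v,w)\,dw\le\varphi(v)\int\varphi$. Also $|\partial\varphi|\le2\varphi|\bar v|^2/n$, so that $\int|\partial\varphi|\ll1$. Now (1) follows from Propositions \ref{pairs} and \ref{siegel}(2), together with \eqref{Psione} and \eqref{phimass}.

For the rest take $\kappa=\kappa_0$. Since $e^{-x}\kappa(x)$ is nonincreasing, $\varphi\gg_a1$ on short vectors. The claims in (2) about typical and separated vectors follow from \S\ref{typical}, Lemma \ref{parallel} and Proposition \ref{siegel}(1).

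To control $Q$, apply Proposition \ref{pairs} to $F_0\cdot(1-\cos Q)^2$, which is a linear combination of the $F_j$. Its integral over $w$ is
\[
\ll n\gamma(v)\int\gamma(w)Q(v,w)^4\,dw\ll n^{-1}\gamma(v)\big(1+\langle\bar v^4\rangle\big)^2 .
\]
By Proposition \ref{siegel}(2), the sum of this over $v$ has expectation $o(1)$. For typical vectors $|Q|\le2+o(1)$ by Cauchy--Schwarz, so $(1-\cos Q)^2\gg Q^4$. Hence the sum of $Q^4$ over separated typical pairs has expectation $o(1)$. This proves (2).

For (3), let $T$ count the typical vectors, $P$ the separated pairs among them, and $U$ the nonzero points of $\Lambda\cap E_n$. Lemma \ref{parallel} gives $T^2\le P+2T(U+1)$, so $T\le\sqrt P+2U+2$. Here $\E P\ll_a1$ by (1). Both $U$ and the number of atypical short vectors have expectation $o(1)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

Let $Y\subseteq Y_K$ be any union of $H$-orbits, chosen for each field in the sequence. Let $\Pi_n(\Lambda)$ be the point process $\{L(v_j)\}_{j\ge1}$ on $\R$. By Proposition \ref{siegel}(1),
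\begin{equation}\label{mean}
\E\,\Pi_n(-\infty,a]\to\tfrac12e^a\qquad(a\in\R).
\end{equation}
So the pairs $(\Pi_n,1_Y)$ are tight, and no points escape to $-\infty$. Let $(\Pi,J)$ be the limit in law along any convergent subsequence. We write $\Pi(f)$ for the sum of $f$ over the points of $\Pi$.

By \eqref{mean} and Corollary \ref{harvest}(3), $\Pi$ has intensity $\frac12e^x\,dx$. Next apply Corollary \ref{harvest}(1) and (2) and Fatou's lemma, and let $a\to\infty$. For admissible $\kappa$ we get
\begin{equation}\label{factorial}
\E\sum_{x,x'}e^{-x}\kappa(x)\,e^{-x'}\kappa(x')\le\Big(\frac12\int\kappa\Big)^2,
\end{equation}
where the sum is over ordered pairs of different points of $\Pi$, counted with multiplicity.

\begin{Lemma}\label{diffusion}
For $s>0$, let $\Pi^s$ be obtained from $\Pi$ by adding to each point an independent Gaussian variable of mean $s$ and variance $2s$. Then $(\Pi^s,J)$ has the same law as $(\Pi,J)$.
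\end{Lemma}

\begin{proof}
Let $(g_1,\dots,g_n)$ be a standard Gaussian vector in the hyperplane $\sum g_i=0$, independent of $\Lambda$. Let $t\in H$ have entries $\exp(g_i\sqrt{s/n})$. Since $\mu_K$ and $Y$ are $H$-invariant, $(\Pi_n(t\Lambda),1_Y(\Lambda))$ has the same law as $(\Pi_n(\Lambda),1_Y(\Lambda))$.

For typical $v$ we have $\langle\bar v^2\rangle\to1$ and $\langle\bar v^4\rangle\to3$. Taylor's formula then gives
\[
L(tv)-L(v)=\frac12\sum_i\bar v_i^2\big(e^{2g_i\sqrt{s/n}}-1\big)=\sqrt{\frac sn}\sum_i(\bar v_i^2-1)g_i+s+o(1)
\]
in probability. Given $\Lambda$, the sums on the right are jointly Gaussian. Their variances are $2s+o(1)$, and their covariances are $sQ(v,w)+o(1)$.

Let $\Pi_n^{s,a}$ consist of the points $L(tv_j)$ with $L(v_j)\le a$. Let $\Pi^{s,a}$ be the part of $\Pi^s$ that comes from the points of $\Pi$ below $a$. By Corollary \ref{harvest}(2), $(\Pi_n^{s,a},1_Y)$ converges to $(\Pi^{s,a},J)$.

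It remains to show that few points come down from above $a$. The displacement preserves the measure $e^x\,dx$. So, for fixed $a'$, the mean of $\Pi^{s,a}(-\infty,a')$ tends to $\frac12e^{a'}$ as $a\to\infty$. By \eqref{mean}, this is also the limiting mean for the whole process $\Pi_n(t\Lambda)$. Fatou's lemma now shows that the expected number of points of $\Pi_n(t\Lambda)$ below $a'$ that are missing from $\Pi_n^{s,a}$ tends to $0$, as first $n$ and then $a$ tend to infinity.
\end{proof}

\subsection{The Poisson law}
Let $f\ge0$ be continuous, compactly supported and not identically zero. Put
\[
m=\frac12\int(1-e^{-f(x)})e^x\,dx,\qquad p_s(x)=\E\big(1-e^{-f(x+s+g\sqrt{2s})}\big).
\]
Then $\sup p_s\to0$ as $s\to\infty$. By Lemma \ref{diffusion},
\begin{equation}\label{laplace}
\E\big[Je^{-\Pi(f)}\big]=\E\Big[J\prod_{x\in\Pi}(1-p_s(x))\Big].
\end{equation}

We claim that $\Pi(p_s)\to m$ in probability. The function $k_s(x)=e^xp_s(x)$ is the convolution of $(1-e^{-f(x)})e^x$ with a Gaussian density of variance $2s$. Hence $\int k_s=2m$, and the admissible function $\kappa=k_s*\kappa_0$ satisfies $\|k_s-\kappa\|_1\to0$. Let $\tilde p_s(x)=\min(p_s(x),e^{-x}\kappa(x))$. The formula for the intensity, together with \eqref{factorial}, gives
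\[
\E\,\Pi(p_s-\tilde p_s)\to0,\qquad \E\,\Pi(\tilde p_s)\to m,\qquad \E\,\Pi(\tilde p_s)^2\le m^2+m\sup p_s .
\]
The claim follows by Chebyshev's inequality. Letting $s\to\infty$ in \eqref{laplace}, we obtain
\begin{equation}\label{final}
\E\big[Je^{-\Pi(f)}\big]=\E[J]\,e^{-m}.
\end{equation}

Take $Y=Y_K$. Then \eqref{final} says that $\Pi$ is the Poisson process of intensity $\frac12e^x\,dx$. The substitution $V=e^x$ gives the first assertion of the theorem.

For the second, fix $f$ and $\eps>0$. Let $Y$ be the union of the orbits on which the mean of $e^{-\Pi_n(f)}$ exceeds $e^{-m}+\eps$. Then \eqref{final} forces $\mu_K(Y)\to0$. The same holds for the orbits on which the mean is less than $e^{-m}-\eps$. All the orbits have the same volume, so a diagonal argument over $\eps$ and a countable dense set of $f$ finishes the proof. \qed

\appendix
\section{Recollections on the zero-free half-plane}\label{sec:app}

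\begin{Theorem}[{\cite[Theorem 1.1]{CT}; see also \cite[Main theorem]{Liu}}]\label{QRH}
For every number field $F$, the function $\zeta_F(s)$ has no zeros in $\Re s>31/32$.
\end{Theorem}

Any absolute constant less than $1$ would serve. Let $\psi_F(x)$ be the sum of $\log\Norm\fp$ over the prime powers $\fp^k$ of $F$ of norm at most $x$. By the explicit formula \cite[Theorem 7.1]{LO} (see also \cite{FSW}), there is an absolute $\delta\in(0,\frac12)$ such that, for $F\ne\Q$ and $x\ge1$,
\begin{equation}\label{PIT}
\psi_F(x)-x\ll\min\big([F:\Q]\,x,\ x^{1-\delta}\log D_F\big).
\end{equation}
The first bound in the minimum is Chebyshev's.

\subsection{Proof of Lemma \ref{ideals}}
Consider the signed measure $d\varpi=(d\psi_K(x)-(1-1/x)\,dx)/\log x$ on $(1,\infty)$. We have
\begin{equation}\label{logzeta}
\log\frac{(s-1)\zeta_K(s)}s=\int_1^\infty x^{-s}\,d\varpi .
\end{equation}
This holds for $\Re s>1$ by the Euler product, and extends to $\Re s>1-\delta$ by \eqref{PIT}.

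\emph{Part (1).} Take $s=1$. By (D), the range $x>z$ contributes $O(z^{-\delta}\log D)=o(1)$. The range $x\le z$ contributes
\[
\sum_{\Norm\fp^k\le z}\frac1{k\,\Norm\fp^k}-\log\log z+O(1).
\]
Adding the terms with $\Norm\fp\le z<\Norm\fp^k$ changes the sum by $O(n/\sqrt z)$. Since $\log z=\sqrt n$, this proves (1).

\emph{Part (3).} Let $m=[F:\Q]$. At most $n/m$ primes of $K$ lie over a prime of $F$, and $\log x/(x-1)$ is decreasing. Hence $\ell\le\frac2m\int_1^zx^{-1}d\psi_F(x)$. Integrate by parts. Use the first bound of \eqref{PIT} for $x\le(\log(3\,\rd(F)))^{1/\delta}$, and the second for larger $x$. The integral is then $\ll\log z+m+m\log\log(3\,\rd(F))$, as required.

\emph{Part (4), and the upper bound in (2) for $x\le D$.} Put $s_0=1+1/\log D$. In any set of ideals, the number of norm at most $x\le D$ is at most $e\,x\sum(\Norm\fm)^{-s_0}$, the sum being over that set. Since $\psi_K(y)\ll y$ for $y\ge z$, we have $\sum_{\Norm\fp>z}(\Norm\fp)^{-s_0}\ll\log\log D$. Together with (1), this gives $\zeta_K(s_0)\le B\rho$, and so $I(x)\le B\rho x$.

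Now put $y=1/(2\sqrt n)$, and let $\Omega(\fr)$ be the number of prime factors of $\fr$. An irregular ideal satisfies
\[
\big(\Norm(\fs\fe)\,e^{-3\ell n}\big)^y+2^{\Omega(\fr)-\sqrt n}\ge1.
\]
For $2\le N\le z$ we have
\[
(1-N^{y-1})^{-1}\le(1-1/N)^{-1}\exp\big(2y\log N/(N-1)\big).
\]
Taking Euler products, the sum of $(\Norm\fm)^{-s_0}$ over irregular ideals is at most $B\rho(e^{-y\ell n}+2^{-\sqrt n})$. This is $o(\rho)$ by (D).

\emph{The asymptotic in (2).} Put $M=\sqrt{n\log D}$. Since $D\ge n^{2n}$, we have $M=o(\log D)$. By \eqref{PIT}, $\psi_K(x)-x\ll Mx^{1-\delta/2}$.

Let $\Re s=\sigma=1-\delta/4$ and $U=(2|s|)^{4/\delta}$. Subtract from \eqref{logzeta} its value at $1$, and take real parts. By partial integration, the range $x>U$ contributes $O(M)$. For $x\le U$ we use $\Re x^{-s}-x^{-1}\le x^{-\sigma}\log x$ against the positive measure $d\psi_K/\log x$, and bound the continuous part trivially. This range contributes at most $C(U^{1-\sigma}+M)$. Hence
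\[
|\zeta_K(s)|\le\rho\,e^{C|s|+CM}\qquad(\Re s=\sigma).
\]

Fix $T\ge1$ and shift the contour to this line. Uniformly for $x\ge D^{1/5}$, we get
\[
\E\,I(xe^{g/T})=\frac1{2\pi i}\int_{\Re s=2}\zeta_K(s)x^se^{s^2/2T^2}\frac{ds}s=\rho x\big(e^{1/2T^2}+o(1)\big).
\]
The function $I$ is nondecreasing, so the case $T=1$ gives $I(x)\le4\rho x$ in this range. For $x\ge D^{1/4}$, monotonicity also gives
\begin{align*}
I(x)\,\Prob(g\ge-\sqrt T)&\le\E\,I(xe^{1/\sqrt T+g/T}),\\
\E\,I(xe^{-1/\sqrt T+g/T})&\le I(x)+4\rho x\,\E\big[e^{g/T}1_{g>\sqrt T}\big].
\end{align*}
Letting first $n$ and then $T$ tend to infinity proves (2). \qed

\end{document}
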